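\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Clusters with irregular edges]
{On the mean curvature flow of surface clusters with irregular edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mean curvature flow of a cluster of hypersurfaces is studied for initial data in which any number of sheets meet at arbitrary angles along closed edges. To each family of planar self-similar expanders along the edges we associate a unique short-time flow which has only triple edges in equilibrium, and we show that its faces and edges are real analytic in space and time. For triple edges such a family exists whatever the initial angles are. The proofs rest on maximal regularity in scale invariant H\"older spaces and on the implicit function theorem.
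\end{abstract}
\maketitle

{\small\noindent
{\bf Mathematics Subject Classification (2020):} Primary: 53E10. Secondary: 35R35, 35K51.\\
{\bf Key words:} Mean curvature flow, triple junctions, self-similar expanders, maximal regularity, analyticity.}

\section{Introduction and Main Results}

This paper deals with systems of hypersurfaces that move by mean curvature, such as the grain boundaries of a polycrystal, in the case that the initial state violates the equilibrium conditions at its junctions.

Let $n\ge1$. A {\em cluster} is a compact set $\Gamma\subset\R^{n+1}$ together with a closed smooth $(n-1)$-dimensional submanifold $E\subset\Gamma$, whose components are called {\em edges}, subject to the following conditions. The set $\Gamma\setminus E$ is a smooth embedded hypersurface, and each of its components, called a {\em face}, carries a constant weight $\sigma>0$, its surface tension. Near each point of $E$ the set $\Gamma$ is the union of $k\ge2$ smooth hypersurfaces with boundary $E$, called {\em sheets}, which meet only along $E$ and have pairwise distinct inner unit conormals $\eta_1,\dots,\eta_k$. At $z\in E$, the half-lines $\R_+\eta_i$ in the plane $(T_zE)^\perp$ form the {\em fan} of $\Gamma$.

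Let $V$ and $H$ denote normal velocity and mean curvature. We look for a smooth family of clusters $\Gamma(t)$, $0<t\le T$, with edge sets $E(t)$, such that
\begin{equation}\label{MCF}
\left\{
\begin{aligned}
V&=H &&\text{on }\ \Gamma(t)\setminus E(t),\\
k=3,\quad \sigma_1\eta_1+\sigma_2\eta_2+\sigma_3\eta_3&=0 &&\text{on }\ E(t),\\
\Gamma(t)&\to\Gamma_0 &&\text{as }\ t\to0 .
\end{aligned}
\right.
\end{equation}
The second line is Herring's balance of forces. A cluster satisfying it is {\em regular}, and a smooth family satisfying the first two lines is a {\em regular flow}. The initial cluster $\Gamma_0$, with edge set $E_0$, is not assumed to be regular. Its angles therefore have to jump at $t=0$, and an edge with $k\ge4$ has to split at once.

The models for this process are planar. An {\em expander} is a properly embedded network $\cN$ in a Euclidean plane, made of finitely many weighted curves, such that $\sqrt t\,\cN$ is a regular flow. Thus the curves end only at triple junctions satisfying Herring's condition, and the curvature vector at $y\in\cN$ is $y^\perp/2$. Each unbounded end of $\cN$ is asymptotic to a half-line issuing from $0$. The {\em type} of $\cN$ is the underlying weighted graph with its ends labelled. A {\em resolution} of $\Gamma_0$ is a family of expanders $\cN_z\subset (T_zE_0)^\perp$, $z\in E_0$, such that the ends of $\cN_z$ correspond one-to-one, with their weights, to the half-lines of the fan at $z$, and the type of $\cN_z$ is locally constant in $z$.

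For a family of clusters $M=(M(t))_{0<t\le T}$ and $P=(s,x)\in(0,T]\times\R^{n+1}$ we put
\[
M^P(t):=s^{-1/2}\big(M(st)-x\big).
\]
We say that $M$ has the {\em profile} $(\Gamma_0,\cN)$ if the following holds for all sequences $P_j=(s_j,x_j)$ with $s_j\to0$.
\begin{itemize}
\item[(P1)] If $x_j\in E_0$ and $x_j\to z$, then $M^{P_j}(t)\to\sqrt t\,\cN_z+T_zE_0$.
\item[(P2)] If $\dist(x_j,E_0)/\sqrt{s_j}\to\infty$, and $s_j^{-1/2}(\Gamma_0-x_j)$ converges to $\Pi$, a hyperplane or the empty set, then $M^{P_j}(t)\to\Pi$.
\end{itemize}
Here convergence is smooth on compact subsets of $(0,\infty)\times\R^{n+1}$, face by face and up to the edges, with multiplicity one and with matching weights. We can now state the main result.

\begin{theorem}\label{th:main}
Let $\Gamma_0\subset\R^{n+1}$ be a cluster and $\cN$ a resolution of $\Gamma_0$. Then there are $T>0$ and a regular flow $\Gamma(t)$, $0<t\le T$, with profile $(\Gamma_0,\cN)$. Its Hausdorff distance from $\Gamma_0$ is $O(\sqrt t)$, its second fundamental form is $O(1/\sqrt t)$, and $\Gamma(t)\to\Gamma_0$ in $C^1$, locally away from $E_0$. Any two regular flows with this profile agree on their common interval of existence. Moreover,
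\[
\mathcal M=\bigcup_{0<t<T}\{t\}\times\big(\Gamma(t)\setminus E(t)\big)
\qquad\text{and}\qquad
\mathcal S=\bigcup_{0<t<T}\{t\}\times E(t)
\]
are real analytic submanifolds of $\R\times\R^{n+1}$.
\end{theorem}

The second theorem supplies resolutions. We call an edge {\em untwisted} if its sheets can be numbered in cyclic order, consistently along the whole edge. Since different edges can be resolved independently, it suffices to consider one of them.

\begin{theorem}\label{th:res}
Let $E_0$ be connected. In {\rm(b)--(d)} all weights equal $1$.
\begin{itemize}
\item[(a)] If $k=3$ and the three weights satisfy the strict triangle inequalities, then $\Gamma_0$ has exactly one resolution by networks with a single junction. No condition on the angles is needed.
\item[(b)] If $E_0$ is untwisted, then $\Gamma_0$ has a resolution, for any $k$ and any angles.
\item[(c)] For each planar fan with $k\ge3$ half-lines there is $\eps>0$ with the following property. If $E_0$ is untwisted and the angles between consecutive sheets differ from those of this fan by less than $\eps$, then $\Gamma_0$ has a resolution by connected trees.
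\item[(d)] Let $\Gamma_0=\partial D_1\cup\partial D_2$, where $D_1,D_2$ are smooth bounded domains whose boundaries meet transversally along $E_0$. Let $\theta(z)$ be the opening angle of $D_1\cap D_2$ at $z$. A resolution by connected trees exists if and only if $\theta<2\pi/3$ on all of $E_0$ or $\theta>\pi/3$ on all of $E_0$. If both conditions hold, there are exactly two.
\end{itemize}
\end{theorem}

\begin{remarks}
(a) By Theorems~\ref{th:main} and \ref{th:res}(a), a double bubble with arbitrary contact angles, which may vary along the edge, evolves by a regular flow in every dimension.
\smallskip\\
(b) The resolution in Theorem~\ref{th:res}(b) is disconnected for $k\ge4$. If the regions around the edge are different grains which must stay separated, then connected networks are needed, as in (c) and (d). Part (c) covers all edges swept out by rotating a planar network about an axis disjoint from it.
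\smallskip\\
(c) Part (d) shows that problem \eqref{MCF} may have several regular solutions, namely one for each resolution. It also exhibits an obstruction that is absent in the plane: every single fan is resolved by a connected tree, but there may be no consistent choice along the edge. We expect that quadruple points are created in this case. This is not proved here.
\smallskip\\
(d) The results have two limitations. Initial clusters with vertices, that is, points at which several edges meet, are not covered. Uniqueness is asserted among flows with a given profile, and not among weak solutions.
\end{remarks}

We now compare these results with earlier work. For planar networks, $n=1$, local existence for regular data goes back to Bronsard and Reitich \cite{BR93}; see \cite{MNPS} for a survey. Expanders were constructed by Schn\"urer and Schulze \cite{SS07} for three half-lines, and by Mazzeo and S\'aez \cite{MS11} for any number. Ilmanen, Neves and Schulze \cite{INS19} used them to start the flow from an irregular planar network. A second proof, with full asymptotic expansions, is due to Lira, Mazzeo, Pluda and S\'aez \cite{LMPS23}.

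For $n\ge2$, regular flows were obtained by Freire \cite{Fr10} for graphs, by Depner, Garcke and Kohsaka \cite{DGK14} for general geometries, and by Schulze and White \cite{SW20} in any codimension. All these authors assume that the initial cluster is regular. Higher regularity along a common edge was studied by Krummel \cite{Kr16}. For very general initial data, Kim and Tonegawa \cite{KT17} construct Brakke flows, whose regularity near the junctions is not provided by the construction. Liao \cite{Li25} studies self-similar solutions for multiphase cones, and Chodosh, Daniels-Holgate and Schulze \cite{CDS24} treat single hypersurfaces with isolated conical points. Hensel and Laux point out in the introduction of \cite{HL23} that the construction of regular solutions from non-regular surface clusters is an open problem, and that the planar gluing arguments do not immediately carry over. Theorem~\ref{th:main} solves this problem for clusters whose singular set consists of smooth edges admitting a resolution. To our knowledge it is the first result of this kind for $n\ge2$.

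Our method is modelled on the treatment of the two-phase Navier-Stokes equations by Pr\"uss and Simonett \cite{PS10}. They describe the interface by a height function and prove that the linearized problem defines an isomorphism. They then obtain the solution from the contraction principle, and its analyticity from the implicit function theorem, with parameters representing a scaling of time and a translation of space. The last device is due to Angenent \cite{An90} and Masuda \cite{Ma80}.

In the present situation no fixed reference configuration is available. The height function is taken over a moving cluster whose edges are at distance of order $\sqrt t$ from each other, and the linearization has coefficients of size $1/t$. Such terms cannot be absorbed by making the time interval short. We control them by a Liouville theorem on the cylinders $\sqrt t\,\cN\times\R^{n-1}$, which reflects the fact, exploited in \cite{MS11}, that expanders are geodesic networks of a negatively curved metric. Passing from a Liouville theorem to an a priori estimate by blow-up is a familiar technique, see \cite{Si97}. The tangential correction of the height function near an edge is adapted from \cite{DGK14}, and viewing three sheets as a system on one half-space is an idea from \cite{KNS78}.

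Section 2 treats expanders and contains the proof of Theorem~\ref{th:res}. In Section~3 we rewrite \eqref{MCF} as an equation over a reference family. Sections 4 and 5 establish maximal regularity for the linearization, and Theorem~\ref{th:main} is proved in Section 6.

\section{Planar Expanders}

The curves of an expander are geodesics of the metric
\[
g=e^{|y|^2/2}|dy|^2,\qquad\text{with Gauss curvature}\quad K=-e^{-|y|^2/2}<0.
\]
This metric is complete. Hence two points are joined by a unique geodesic, and the distance function, the distance from a convex set, and the Busemann functions are convex; see \cite{BGS85}.

Let $(r,\vartheta)$ be polar coordinates and $G(r):=re^{r^2/4}$. If $\psi$ is the angle between a geodesic and the radial direction, then $p=G(r)\sin\psi$ is constant by Clairaut's relation. Consequently, for large $r$ every geodesic ray has the form
\begin{equation}\label{end}
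\vartheta(r)=\theta-\int_r^\infty\frac{p\,d\rho}{\rho\sqrt{G(\rho)^2-p^2}} .
\end{equation}
We call $\theta$ its {\em direction}. It depends smoothly on the initial point and the initial vector. The integral in \eqref{end} and all its derivatives in $(r,p)$ have Gaussian decay in $r$, uniformly for bounded $p$. Moreover,
\begin{equation}\label{decay}
G(r)\big(|\vartheta(r)-\theta|+|\partial_p\vartheta(r)|\big)\to0\qquad(r\to\infty).
\end{equation}
Since $G$ is the $g$-length of $\partial_\vartheta$, rays with the same direction are asymptotic.

A ray which starts at radius $a>0$ with $\psi\in(0,\pi/2]$ sweeps out the polar angle
\begin{equation}\label{Theta}
\Theta(a,\psi)=\int_1^\infty\frac{\sin\psi\;dq}{(1+\rho^2/2)\,q\sqrt{q^2-\sin^2\psi}},
\qquad\text{where } G(\rho)=qG(a).
\end{equation}
Without the factor $1+\rho^2/2$ the integral equals $\psi$. Therefore $\Theta(a,\psi)$ decreases strictly from $\psi$ to $0$ as $a$ runs through $(0,\infty)$, and $\Theta(a,\psi)\le\psi/(1+a^2/2)$.

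\begin{lemma}\label{le:exp}
\begin{itemize}
\item[(a)] From each point $y$ there is exactly one ray with direction $\theta$, and its initial unit vector $e(y,\theta)$ is smooth in $(y,\theta)$. Two distinct directions are joined by exactly one geodesic line, which depends smoothly on them.
\item[(b)] There is at most one expander with a given type and given distinct directions. If there is one, then there is one of the same type for all nearby directions, and it depends smoothly on them.
\item[(c)] For three distinct directions, and weights satisfying the strict triangle inequalities, there is an expander with a single junction.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The normal component $J$ of a Jacobi field solves $J''=-KJ$, so $J^2$ is convex. By \eqref{decay}, if a variation of a ray leaves its direction unchanged to first order, then $J\to0$ at infinity. In that case $J(0)=0$ forces $J\equiv0$. Hence the map from initial unit vectors at $y$ to directions is a local diffeomorphism of the circle. Moving $y$ to $0$ shows that it has degree one, so it is a diffeomorphism.

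Lines through $0$ join opposite directions. A line at distance $a>0$ from $0$ is symmetric about its closest point, and its directions enclose the angle $2\Theta(a,\pi/2)$. This angle takes each value in $(0,\pi)$ exactly once. The dependence is smooth because no Jacobi field $J\ne0$ tends to zero at both ends.
\smallskip\\
(b) Components without junctions are covered by (a). Regard the positions $y_1,\dots,y_m$ of the junctions as variables, let $b_\theta$ be the Busemann function of the direction $\theta$, and put
\[
\Psi(y_1,\dots,y_m)=\sum_{\text{bounded arcs}}\sigma\, d_g(y_a,y_b)+\sum_{\text{unbounded arcs}}\sigma\, b_{\theta}(y_a).
\]
This function is convex. As $\nabla b_\theta=-e(\cdot,\theta)$, its gradient is smooth in the junctions and the directions near an expander, and the equation $\nabla\Psi=0$ is Herring's condition.

Let $(\dot y_a)$ be in the kernel of the Hessian at an expander. It induces Jacobi fields on all arcs, with $J\to0$ on the ends. At a junction, let $n_i$ be the $g$-unit normals of the three arcs. Then $J_i=g(\dot y_a,n_i)$ and $\sum\sigma_iJ_i'n_i=0$, whence $\sum\sigma_iJ_iJ_i'=0$. On the ends $JJ'\to0$, since $J^2$ is convex and tends to zero. Integration by parts gives $\sum\sigma\int(J'^2-KJ^2)=0$. So $J\equiv0$, and $\dot y_a=0$ because the $n_i$ span the plane.

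The implicit function theorem now yields the smooth continuation, and embeddedness persists by \eqref{end}. Uniqueness holds since a convex function with a nondegenerate critical point has no other one.
\smallskip\\
(c) Let $2\delta$ be the smallest angle between the directions $\theta_i$, and let $|y|$ be large. At least two of the $\theta_i$ make an angle $\ge\delta$ with $y$. By \eqref{Theta}, a ray from $y$ with such a direction first moves inward, and its distance $a$ from $0$ satisfies $\delta\le\pi/(1+a^2/2)$. So $p$ is bounded, and the Euclidean direction of $e(y,\theta_i)$ is $-y/|y|+o(1)$. By the triangle inequalities the vector field $\sum\sigma_ie(y,\theta_i)$ points inward on large circles. Hence it has a zero, which is the required junction.
\end{proof}

By part (b), every resolution depends smoothly on $z\in E_0$.

\medskip\noindent
{\bf Proof of Theorem~\ref{th:res}.}
Assertion (a) follows from Lemma~\ref{le:exp}(b),(c).

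For (b), divide the sheets into consecutive blocks of two, with one block of three if $k$ is odd. Resolve each block by the line or the triod of Lemma~\ref{le:exp}. We have to check that these pieces are disjoint when there are several blocks. The line joining the first and last directions of a block bounds a closed convex half-plane whose directions include those of this block and none of the others. Two geodesics cross at most once, so these half-planes are disjoint. The distance from the half-plane of the triod is convex along the three rays and tends to zero. If it were positive at the junction, it would decrease strictly in all three directions, contradicting Herring's condition. So the triod lies in its half-plane.

For (c) we use the theorem of Mazzeo and S\'aez \cite{MS11}: every fan with unit weights and at least three half-lines is the asymptotic cone of an expander which is a connected tree. Lemma~\ref{le:exp}(b) continues this tree to all nearby fans.

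In (d), a tree with four ends has two junctions, and each of them joins two adjacent ends. So there are two possible types. Consider the one in which each junction joins the ends bounding a sector of angle $\theta$, and let $e_1$ bisect these sectors. By uniqueness, an expander of this type shares the two reflection symmetries of the fan. Its junctions are therefore $\pm ae_1$ with $a>0$, and its unbounded arcs leave them with $\psi=\pi/3$. It exists precisely if $\theta=2\Theta(a,\pi/3)$ for some $a$, that is, if $\theta<2\pi/3$. Likewise, the other type exists precisely if $\pi-\theta<2\pi/3$. The type of a resolution is constant on $E_0$, and (d) follows. \hfill$\square$

\section{Reduction to a Reference Family}

From now on $\Gamma_0$, a resolution $\cN$, and $\alpha\in(0,1)$ are fixed. We also fix a smooth function $\chi$ with values in $[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[3/2,\infty)$.

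Let $M(t)$, $0<t\le T$, be a smooth family of clusters with triple edges $S(t)$ and with profile $(\Gamma_0,\cN)$. Every sequence $M^{P_j}$ with $x_j\in M(s_j)$ has a subsequence converging smoothly on compact subsets of $(0,1]\times\R^{n+1}$. For $s_j\to0$ this follows from (P1) and (P2), and otherwise from the smoothness of $M$. Thus the geometry of $M(t)$ is uniformly controlled on the scale $\sqrt t$.

In particular, for all small $c>0$ there are {\em collar coordinates} $(\varrho,z)\in[0,4c\sqrt t)\times S(t)$ on each of the three sheets at $S(t)$, where $\varrho$ is the distance from $S(t)$ within the sheet and $z$ is the foot point. We extend the conormals by $\eta_i=\nabla\varrho$. Locally, we choose unit normals $\nu_i$ so that the three frames $(\eta_i,\nu_i)$ of the plane $(T_zS)^\perp$ have the same orientation.

For $P=(s,x)$ with $x\in M(s)$ we select a time preserving chart of $M^P$ around $(1,0)$, defined for times $t\le1$ close to $1$. If $x$ lies in the part $\varrho\le2c\sqrt s$ of a collar, the chart describes all three sheets in collar coordinates. Otherwise it describes one face. By compactness, the size of these charts and all their derivatives are controlled independently of $P$. A quantity on $M$ will be called {\em asymptotically small} if, after rescaling, it tends to zero with all derivatives in these charts, uniformly as $s\to0$.

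If in addition all $M(t)$ are regular clusters, we call $M$ a {\em reference family}. The limits in (P1) and (P2) are regular flows. Therefore $\sqrt t\,(V-H)$ is asymptotically small on every reference family.

\begin{lemma}\label{le:ref}
A reference family exists for some $T>0$. It can be chosen to converge smoothly to $\Gamma_0$ away from $E_0$.
\end{lemma}

\begin{proof}
(i) Write the points of a tubular neighborhood of $E_0$ as $z+y$ with $y\in(T_zE_0)^\perp$ and $|y|<r_0$. Let $(r,\vartheta)$ be polar coordinates for $y$ in a local frame. The sheets of $\Gamma_0$ are given by
\[
\vartheta=\theta_l(z)+h_l(z,r),\qquad l=1,\dots,k,
\]
where $h_l$ is smooth up to $r=0$ and $h_l(z,0)=0$. For $R_0$ large, the part of $\cN_z$ in $r\ge R_0$ consists of the ends $\vartheta=\theta_l(z)+\psi_l(z,r)$. By \eqref{end} and Lemma~\ref{le:exp}(b), all derivatives of $\psi_l$ have Gaussian decay in $r$, uniformly in $z$. We enlarge $R_0$ and decrease $r_0$ until $|\psi_l|+|h_l|$ is less than half the smallest angle between the sheets.

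For small $t$ we define $\tilde M(t)$ as follows. In $r\le R_0\sqrt t$ it is $\{z+\sqrt t\,y:y\in\cN_z\}$. In $R_0\sqrt t\le r<r_0$ it consists of the $k$ disjoint sheets
\[
\vartheta=\theta_l(z)+\chi\Big(\frac{2r}{r_0}\Big)\psi_l\Big(z,\frac r{\sqrt t}\Big)
+\Big(1-\chi\Big(\frac{r}{R_0\sqrt t}\Big)\Big)h_l(z,r).
\]
Outside the tube it equals $\Gamma_0$. The definition does not depend on the frame or on the numbering of the sheets, and it gives a smooth family of clusters with triple edges.

Under the rescalings in (P1), the tubular coordinates become linear, the dependence on $z$ disappears, and the terms containing $h_l$ tend to zero with all derivatives. Under the rescalings in (P2), the last cut-off factor equals $1$, and the terms containing $\psi_l$ tend to zero with all derivatives by their Gaussian decay. So $\tilde M$ has the required profile.
\smallskip\\
(ii) By (P1), Herring's condition holds on the edges of $\tilde M$ up to an asymptotically small error. Hence there are unique small angles $\beta_i$ with $\sum\beta_i=0$ such that the vectors $\cos\beta_i\,\eta_i+\sin\beta_i\,\nu_i$ satisfy it exactly, and the $\beta_i$ are asymptotically small. In each collar replace the $i$-th sheet by the graph of the normal field $\chi(\varrho/(c\sqrt t))\,\varrho\tan\beta_i\,\nu_i$. This leaves the edges and the profile unchanged and makes the clusters regular.
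\end{proof}

Let $M$ be a reference family. Our unknown is a normal vector field $U=u\nu$ on the faces of $M$. On an edge, the only linear relation between the normals is $\sum\sigma_i\nu_i=0$. Hence the three values $u_i$ are the normal components of one vector in $(T_zS)^\perp$ if and only if
\begin{equation}\label{match}
\sigma_1u_1+\sigma_2u_2+\sigma_3u_3=0\qquad\text{on } S(t).
\end{equation}
In this case the vector is
\[
\Lambda_z(u_1,u_2,u_3):=\Big(\sum\sigma_j\nu_j\otimes\nu_j\Big)^{-1}\sum\sigma_ju_j\nu_j ,
\]
with the normals taken at $z$ and the inverse taken in $(T_zS)^\perp$. This formula makes sense for arbitrary triples. We put $\xi=U$ outside the collars, and on the $i$-th sheet of a collar
\begin{equation}\label{xi}
\xi_i(\varrho,z)=u_i\nu_i+\chi\Big(\frac{\varrho}{c\sqrt t}\Big)
\Big(\Lambda_z(u_1,u_2,u_3)\cdot\eta_i(0,z)\Big)\eta_i ,
\end{equation}
where $u_1,u_2,u_3,\nu_i$ and the last factor $\eta_i$ are evaluated at $(\varrho,z)$. Under \eqref{match} the three fields $\xi_i$ agree on $S(t)$ and are orthogonal to it. Let $X_U:=\mathrm{id}+\xi$.

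We next introduce the function spaces. Let $U$ and $f$ be normal fields on the faces, and let $b$ be a field on $S$ with values in $(TS)^\perp$. For $P=(s,x)$ put
\[
(U^P,f^P,b^P)(t,y):=\big(s^{-1/2}U,\ s^{1/2}f,\ b\big)(st,x+\sqrt s\,y).
\]
Let $|\cdot|_\gamma$ be the norm of the parabolic H\"older space $C^{\gamma/2,\gamma}$ in the chart at $P$. For $a\in(0,T]$ we define Banach spaces of fields on $(0,a]$ by
\begin{equation}\label{spaces}
\begin{aligned}
\EE(a)&:=\{U:\ \eqref{match}\text{ holds and } \|U\|_{\EE(a)}:=\sup_{s\le a,\,x}|U^P|_{2+\alpha}<\infty\},\\
\FF(a)&:=\{(f,b):\ \|(f,b)\|_{\FF(a)}:=\sup_{s\le a,\,x}\big(|f^P|_{\alpha}+|b^P|_{1+\alpha}\big)<\infty\}.
\end{aligned}
\end{equation}
Other choices of charts or of $c$ give equivalent norms. No initial condition is imposed; its role is played by the bound $|U|\le C\sqrt t$.

If $\|U\|_{\EE(a)}$ is small, then $X_U(M(t))$ is a cluster with triple edges. Let $V_U$ and $H_U$ be its normal velocity and mean curvature with respect to the unit normal $\nu_U$ close to $\nu$, and let $\eta_{U,i}$ be its conormals, all pulled back to $M$. For parameters $(\lambda,v)\in\R\times\R^{n+1}$ we set
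\begin{equation}\label{Phi}
\Phi(U,\lambda,v):=\Big(\big(V_U-v\cdot\nu_U-\lambda H_U\big)\nu,\ \ \pi\sum\sigma_i\eta_{U,i}\Big),
\end{equation}
where $\pi$ is the orthogonal projection onto $(TS)^\perp$. This projection is injective on the normal planes of the displaced edge. So $\Phi(U,1,0)=0$ if and only if $X_U(M)$ satisfies the first two lines of \eqref{MCF}. The associated linear operator is
\begin{equation}\label{L}
LU:=\Big(\big(\partial_t^\perp u-\Delta u-|A|^2u\big)\nu,\ \
\sum\sigma_i\big(\partial_{\eta_i}u_i+A_i(\eta_i,\eta_i)\,\xi\cdot\eta_i\big)\nu_i\Big).
\end{equation}
Here $\partial_t^\perp$ is the time derivative along the normal trajectories of $M$, and $A(\eta,\eta)=\nu\cdot D_\eta\eta$ is the second fundamental form. Note that $L$ does not depend on $c$.

\begin{proposition}\label{pr:Phi}
There is $r_1>0$, independent of $a$, such that $\Phi$ is real analytic with values in $\FF(a)$ for $\|U\|_{\EE(a)}+|\lambda-1|+|v|<r_1$, and its second derivatives are bounded there independently of $a$. Moreover,
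\begin{equation}\label{DPhi}
\begin{aligned}
\Phi(0,1,0)&=\big((V-H)\nu,\,0\big),\\
D_U\Phi(0,1,0)U&=LU+\big((\xi^\top\cdot\nabla(V-H))\,\nu,\,0\big),
\end{aligned}
\end{equation}
where $V,H$ refer to $M$ and $\xi^\top=\xi-U$.
\end{proposition}

\begin{proof}
In the chart at $P$, the first component of $\Phi^P$ is a function of $\lambda$, $\sqrt s\,v$ and the values of $U^P$, $\nabla U^P$, $\nabla^2U^P$, $\partial_tU^P$ on one or three sheets. The second component is a function of $U^P$ and $\nabla U^P$. These functions are smooth in the base point and holomorphic in the remaining variables, on a neighborhood and with bounds that do not depend on $P$. Since H\"older spaces are Banach algebras, the first assertion follows.

A normal variation $u\nu$ changes $V$ by $\partial_t^\perp u$ and $H$ by $\Delta u+|A|^2u$. A tangential variation only shifts the point at which $V-H$ is evaluated. On an edge, the variation of $\eta_i$ is orthogonal to $\eta_i$, and its component along $S$ is removed by $\pi$. Its $\nu_i$-component is
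\[
\nu_i\cdot\partial_{\eta_i}\xi_i=\partial_{\eta_i}u_i+A_i(\eta_i,\eta_i)\,\xi\cdot\eta_i .
\]
This proves \eqref{DPhi}.
\end{proof}

The following lemma shows that every nearby family can be written in our parametrization.

\begin{lemma}\label{le:graph}
Let $M_j$ be smooth families of regular clusters on $(0,a_j]$, $a_j\le T$. Suppose that for all $P_j\in(0,a_j]\times\R^{n+1}$, whenever a subsequence of $M^{P_j}$ converges on $(0,1]\times\R^{n+1}$, the same subsequence of $M_j^{P_j}$ has the same limit. Then for large $j$ we have $M_j=X_{U_j}(M)$ on $(0,a_j]$, with $\|U_j\|_{\EE(a_j)}\to0$.
\end{lemma}

\begin{proof}
By compactness, $M_j^P$ is close to $M^P$ near $(1,0)$ in every $C^l$-norm, uniformly in $P$. Consider a collar chart; the other case is a simpler version of it. Extend the sheets of $M^P$ and $M_j^P$ slightly across their edges, preserving this closeness. Let $d_i$ and $d_{j,i}$ be the signed distance functions of the extensions. For fixed $(t,\varrho,z)$, let $x_i$ be the corresponding point on the $i$-th sheet of $M^P$, and consider the system
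\begin{equation}\label{graph}
d_{j,i}\big(x_i+\xi_i(u_1,u_2,u_3)\big)=0,\qquad i=1,2,3,
\end{equation}
with $\xi_i$ given by \eqref{xi}. If $d_{j,i}$ is replaced by $d_i$, then $u=0$ is a solution, and the Jacobian there is the identity. By the implicit function theorem \eqref{graph} has a unique small solution. It is smooth in $(t,\varrho,z)$ and tends to zero with all derivatives as $j\to\infty$.

For $\varrho=0$ there is a unique small $\xi^0\in(T_zS)^\perp$ such that $z+\xi^0$ lies on the edge of $M_j^P$. The numbers $u_i=\xi^0\cdot\nu_i$ solve \eqref{graph}, so they form the solution just found. Thus \eqref{match} holds and $X_U$ maps edge to edge. Being $C^1$-close to the identity, $X_U$ maps each sheet locally onto the corresponding sheet of $M_j^P$. In particular $U$ does not depend on the extensions, and the local solutions fit together.

Finally, the hypothesis implies that $M_j(t)$ lies within distance $o(\sqrt t)$ of $M(t)$, uniformly in $t\le a_j$. So no part of $M_j(t)$ is missed.
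\end{proof}

\section{The Linearized Problem on an Expanding Cylinder}

Here we study $L$ on the limits occurring in (P1) and (P2).

\begin{proposition}\label{pr:Liouville}
Let $M(t)$, $0<t\le1$, be a static hyperplane, or let $M(t)=\sqrt t\,\cN_0\times\R^{n-1}$ for an expander $\cN_0$. Suppose that $U$ is locally of class $C^{1+\alpha/2,2+\alpha}$ up to the edges and satisfies \eqref{match}, $LU=0$ and $|U|\le\sqrt t$. Then $U=0$.
\end{proposition}

\begin{proof}
On a hyperplane, $u$ is a bounded solution of the heat equation with initial value zero, so it vanishes. We turn to the second case.
\smallskip\\
(i) For $\tau=\log t\le0$, $y\in\cN_0$ and $z\in\R^{n-1}$ put
\[
w(\tau,y,z):=t^{-1/2}u(t,\sqrt t\,y,z),\qquad\text{so that } |w|\le1 .
\]
A prime denotes the derivative with respect to Euclidean arc length on $\cN_0$, and $e$ is the unit tangent. Let $\varphi=|y|^2/4$, and let $\kappa=y\cdot\nu/2$ be the curvature. Then $\varphi'=y\cdot e/2$ and $\varphi''=\frac12+\kappa^2$. The first component of $LU=0$ becomes
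\begin{equation}\label{w}
\partial_\tau w=w''+\varphi'w'+\big(\kappa^2-\tfrac12\big)w+e^\tau\Delta_zw .
\end{equation}
For $W:=e^\varphi w$ this is equivalent to
\begin{equation}\label{W}
\partial_\tau W=e^{\varphi}\big(e^{-\varphi}W'\big)'-W+e^\tau\Delta_zW .
\end{equation}

At a junction we orient the arcs by $e=\eta_i$ and write $w_i=\zeta\cdot\nu_i$ with $\zeta\in\R^2$. The second component of $LU=0$ says that $w_i'+\kappa_i\,\zeta\cdot\eta_i$ is independent of $i$. We have
\[
e^{-\varphi}W_i'-\big(w_i'+\kappa_i\,\zeta\cdot\eta_i\big)
=\tfrac12\big[(y\cdot\eta_i)(\zeta\cdot\nu_i)-(y\cdot\nu_i)(\zeta\cdot\eta_i)\big].
\]
The right side is $\frac12\det(y,\zeta)$, computed in the frame $(\eta_i,\nu_i)$, so it is independent of $i$ as well. Hence the junction conditions reduce to
\begin{equation}\label{Wbc}
\sum\sigma_iW_i=0,\qquad W_1'=W_2'=W_3' .
\end{equation}
(ii) We show that $W$ is bounded. Choose $R$ so large that the part of $\cN_0$ in $|y|\ge R$ consists of its ends, and that $\kappa^2\le1/4$ there. On this part both $e^{-\varphi}$ and $e^{-(\tau-\tau_0)/4}$ are supersolutions of \eqref{w}. For the first function this is seen by putting $W=1$ in \eqref{W}.

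The maximum principle holds for bounded solutions of \eqref{w} on an end, because the right side of \eqref{w}, applied to $1+|y|^2+|z|^2$, is bounded by a multiple of this function. It gives
\[
|w|\le e^{R^2/4}e^{-\varphi}+e^{-(\tau-\tau_0)/4}\qquad\text{for } |y|\ge R,\ \ \tau_0\le\tau\le0 .
\]
Letting $\tau_0\to-\infty$ we obtain $|W|\le e^{R^2/4}$ on the ends. The same bound is obvious for $|y|\le R$.
\smallskip\\
(iii) Let $\omega(y,z)$ be smooth with compact support. Multiply \eqref{W} by $\sigma W\omega^2e^{-\varphi}$, integrate over $\cN_0\times\R^{n-1}$ and integrate by parts. The junction terms cancel by \eqref{Wbc}. Young's inequality then yields
\[
\frac12\frac{d}{d\tau}\int\sigma W^2\omega^2e^{-\varphi}
\le\int\sigma\big(-\omega^2+|\omega'|^2+e^\tau|\nabla_z\omega|^2\big)W^2e^{-\varphi}.
\]
Take $\omega=e^{-\langle z\rangle/2}\chi(|(y,z)|/\rho)$ with $\langle z\rangle=(1+|z|^2)^{1/2}$, and let $\rho\to\infty$. Since $W$ is bounded and $e^\tau\le1$, the function
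\[
I(\tau):=\int\sigma W^2e^{-\varphi-\langle z\rangle}
\]
is bounded and satisfies $I(\tau)\le e^{-3(\tau-\tau_0)/2}I(\tau_0)$ for $\tau_0\le\tau\le0$. Letting $\tau_0\to-\infty$ gives $I\equiv0$.
\end{proof}

\section{The Linearized Problem on a Reference Family}

We first record the classical theory at positive times. In collar coordinates the three sheets induce the same metric $d\varrho^2+g_S$ along the edge. So the principal part of \eqref{match} and \eqref{L}, with frozen coefficients, is
\begin{equation}\label{model}
\left\{
\begin{aligned}
\partial_tu_i-\partial_\varrho^2u_i-\Delta_zu_i&=f_i&&\text{in } \{\varrho>0\},\quad i=1,2,3,\\
\textstyle\sum\sigma_iu_i&=0&&\text{on } \{\varrho=0\},\\
\textstyle\sum\sigma_i(\partial_\varrho u_i)\nu_i&=b&&\text{on } \{\varrho=0\}.
\end{aligned}
\right.
\end{equation}
Let $\mu$ and $\zeta$ be the Laplace and Fourier variables of $t$ and $z$, with $\operatorname{Re}\mu\ge0$ and $(\mu,\zeta)\ne0$. The decaying solutions of the homogeneous equations are $c_ie^{-\omega\varrho}$, where $\omega=(\mu+|\zeta|^2)^{1/2}\neq0$. The boundary symbol is therefore
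\[
(c_1,c_2,c_3)\mapsto\Big(\sum\sigma_ic_i,\ -\omega\sum\sigma_ic_i\nu_i\Big).
\]
It is invertible, since its second component vanishes only if $c_1=c_2=c_3$. Thus the Lopatinskii-Shapiro condition holds.

Solonnikov's theory of parabolic systems \cite{So65} now provides two facts; see \cite{DGK14} for the localization on a cluster.
\begin{itemize}
\item[(S1)] Local Schauder estimates of every order hold in the charts, up to the edge. They persist under small perturbations of the coefficients.
\item[(S2)] Let $0<a_0<a\le T$, and let the data $(f,b)\in C^{\alpha/2,\alpha}\times C^{(1+\alpha)/2,1+\alpha}$ on $[a_0,a]$ vanish near $t=a_0$. Then the problem $LU=(f,b)$, \eqref{match}, $U(a_0)=0$ has a unique solution in $C^{1+\alpha/2,2+\alpha}$. It is bounded in terms of the data, with a constant depending on $a_0$ but not on $a$.
\end{itemize}
The next theorem extends this to $a_0=0$, where the coefficients are singular.

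\begin{theorem}\label{th:MR}
Let $M$ be a reference family on $(0,T]$. Then $L:\EE(a)\to\FF(a)$ is an isomorphism for every $a\in(0,T]$, and $\|L^{-1}\|\le K_0$ with $K_0$ independent of $a$.
\end{theorem}

\begin{proof}
(i) The operator $L$ commutes with parabolic rescaling. Since the charts are uniform, $L$ is bounded, and (S1) gives
\begin{equation}\label{Schauder}
\|U\|_{\EE(a)}\le C\Big(\|LU\|_{\FF(a)}+\sup_{t\le a}t^{-1/2}|U|\Big)
\end{equation}
with $C$ independent of $a$.
\smallskip\\
(ii) We claim that there are $a_1>0$ and $C$ such that
\begin{equation}\label{sup}
\sup_{t\le a}t^{-1/2}|U|\le C\|LU\|_{\FF(a)}\qquad\text{for } a\le a_1,\ U\in\EE(a).
\end{equation}
Otherwise there are $a_j\to0$ and $U_j\in\EE(a_j)$ with $\sup t^{-1/2}|U_j|=1$ and $\|LU_j\|_{\FF(a_j)}\to0$. By \eqref{Schauder} the norms $\|U_j\|_{\EE(a_j)}$ are bounded. Choose $P_j=(s_j,x_j)$ with $s_j\le a_j$ and $|U_j(P_j)|\ge\sqrt{s_j}/2$.

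After passing to a subsequence, $\dist(x_j,E_0)/\sqrt{s_j}$ either stays bounded or tends to infinity. By (P1) or (P2), respectively, $M^{P_j}$ subconverges to a translate of $\sqrt t\,\cN_z+T_zE_0$ or to a static hyperplane. By the Arzel\`a-Ascoli theorem the fields $U_j^{P_j}$ subconverge to a field $U$ on this limit, locally uniformly for $0<t\le1$, together with two space derivatives and one time derivative. The limit satisfies \eqref{match}, $LU=0$, $|U|\le\sqrt t$ and $|U(1,0)|\ge1/2$. This contradicts Proposition~\ref{pr:Liouville}.
\smallskip\\
(iii) Estimates \eqref{Schauder} and \eqref{sup} give
\begin{equation}\label{apriori}
\|U\|_{\EE(a)}\le K_0\|LU\|_{\FF(a)}
\end{equation}
for $a\le a_1$. For $a>a_1$ apply (S2) to $(1-\chi(2t/a_1))U$ on $[a_1/4,a]$. The commutator with the cut-off function is supported in $t\le a_1$, where $U$ has already been estimated. So \eqref{apriori} holds for all $a\le T$, with a larger $K_0$.
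\smallskip\\
(iv) To prove surjectivity, let $(f,b)\in\FF(a)$. The data $(1-\chi(t/\eps))(f,b)$ are bounded in $\FF(a)$, uniformly in $\eps$, and vanish for $t\le\eps$. Let $U_\eps$ be the solution given by (S2) on $[\eps/2,a]$, extended by zero. Then $U_\eps\in\EE(a)$, and these fields are uniformly bounded by \eqref{apriori}. As $\eps\to0$, a subsequence converges locally in $t>0$ to some $U\in\EE(a)$ with $LU=(f,b)$.
\end{proof}

\section{The Nonlinear Problem}

We first solve $\Phi(U,1,0)=0$ over the family of Lemma~\ref{le:ref}. The resulting flow is itself a reference family, and we use it as such to prove uniqueness and analyticity.

\begin{theorem}\label{th:nonlinear}
Let $M$ be a reference family. For small $a>0$ the equation $\Phi(U,1,0)=0$ has a smooth solution $U\in\EE(a)$ such that $t^{-1/2}U$ is asymptotically small. Consequently, $\Gamma:=X_U(M)$ is a regular flow with profile $(\Gamma_0,\cN)$.
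\end{theorem}

\begin{proof}
(i) Write $\Phi(U,1,0)=LU+N(U)$. Recall that $\sqrt t\,(V-H)$ is asymptotically small. So Proposition~\ref{pr:Phi} gives
\[
\|N(0)\|_{\FF(a)}\le\delta(a),\qquad \|DN(U)\|\le\delta(a)+C\|U\|_{\EE(a)},
\]
where $\delta(a)\to0$ as $a\to0$ and $C$ is independent of $a$. Fix a small $r\in(0,r_1)$ with $CK_0r\le1/4$. Then choose $a$ so small that $K_0\delta(a')\le\min\{1/4,r/2\}$ for all $a'\le a$. By Theorem~\ref{th:MR}, the map $U\mapsto-L^{-1}N(U)$ sends the closed ball of radius $r$ in $\EE(a)$ into itself and has Lipschitz constant at most $1/2$. Let $U$ be its fixed point. The restriction of $U$ to $(0,a']$ solves the same equation, and \eqref{apriori} yields
\begin{equation}\label{small}
\|U\|_{\EE(a')}\le2K_0\,\delta(a')\qquad\text{for all } a'\le a.
\end{equation}
(ii) In each chart, $U^P$ solves a nonlinear system for one or three functions, with smooth coefficients bounded independently of $P$. For small $r$ its linearization at $U^P$ is a small perturbation of the one at $0$. Applying (S1) to difference quotients, in the usual way, we find that $U$ is smooth and that all derivatives of $U^P$ are bounded uniformly in $P$. Interpolation with \eqref{small} shows that they tend to zero as $s\to0$. Hence $\Gamma^{P_j}$ and $M^{P_j}$ have the same limits whenever $s_j\to0$.
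\end{proof}

\noindent
{\bf Proof of Theorem~\ref{th:main}.}
(i) {\em Existence.} Apply Theorem~\ref{th:nonlinear} to the family $M$ of Lemma~\ref{le:ref}, and put $T=a$. The bounds for the Hausdorff distance and the curvature follow from (P1) and (P2) by compactness. Away from $E_0$, the family $M(t)$ converges smoothly to $\Gamma_0$, while $\xi$ and $\nabla\xi$ tend to zero by \eqref{small}. This gives the convergence in $C^1$.
\smallskip\\
(ii) {\em Uniqueness.} Let $\Gamma$ and $\Gamma'$ be regular flows on $(0,T]$ with profile $(\Gamma_0,\cN)$. From now on the reference family is $M=\Gamma$. Then \eqref{DPhi} reads
\begin{equation}\label{exact}
\Phi(0,1,0)=0,\qquad D_U\Phi(0,1,0)=L .
\end{equation}
By Theorem~\ref{th:MR} and Proposition~\ref{pr:Phi} there is $r>0$ such that, for every $a\le T$, the only solution of $\Phi(U,1,0)=0$ with $\|U\|_{\EE(a)}\le r$ is $U=0$.

Let $t_1\ge0$ be the largest number such that $\Gamma=\Gamma'$ on $(0,t_1]$. Suppose that $t_1<T$, and let $a_j\downarrow t_1$. The hypothesis of Lemma~\ref{le:graph} holds for $M_j=\Gamma'$ on $(0,a_j]$. If $t_1=0$, this is because the two flows have the same profile. If $t_1>0$, it is because they are smooth and agree up to $t_1$. Hence $\Gamma'=X_{U_j}(\Gamma)$ on $(0,a_j]$, with $\Phi(U_j,1,0)=0$ and $\|U_j\|_{\EE(a_j)}\to0$. So $U_j=0$ for large $j$, which contradicts the choice of $t_1$.
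\smallskip\\
(iii) {\em Analyticity.} Fix $t_0<a<T$ and $x_0\in\Gamma(t_0)$. If $x_0\in E(t_0)$, let $\Pi_0=T_{x_0}E(t_0)$. Otherwise let $\Pi_0=T_{x_0}\Gamma(t_0)$, and choose $c$ so small that $x_0$ lies outside the collars. In both cases \eqref{xi} shows that
\begin{equation}\label{perp}
\xi(t_0,x_0)\perp\Pi_0\qquad\text{for every } U\in\EE(a).
\end{equation}

By \eqref{exact}, Theorem~\ref{th:MR} and the analytic implicit function theorem, the zeros of $\Phi$ near $(0,1,0)$ form the graph of a real analytic map
\[
(\lambda,v)\mapsto U_{\lambda,v}\in\EE(a).
\]
On the other hand, for $(\lambda,v)$ near $(1,0)$ the families
\[
\Gamma_{\lambda,v}(t):=\Gamma(\lambda t)+tv,\qquad 0<t\le a,
\]
consist of regular clusters and satisfy $V-v\cdot\nu=\lambda H$. Their rescalings are
\[
\Gamma_{\lambda,v}^P(t)=\Gamma^P(\lambda t)+t\sqrt s\,v .
\]
As $a<T$, the families $\Gamma^P$ with $s\le a$ are precompact on a time interval that extends beyond $1$. Hence Lemma~\ref{le:graph} applies to $\Gamma_{\lambda_j,v_j}$ for any sequence $(\lambda_j,v_j)\to(1,0)$. It represents these families by zeros of $\Phi(\cdot,\lambda_j,v_j)$ which tend to $0$ in $\EE(a)$. We conclude that
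\[
\Gamma_{\lambda,v}=X_{U_{\lambda,v}}(\Gamma)\qquad\text{for all $(\lambda,v)$ near } (1,0).
\]

Let $\xi_{\lambda,v}$ be the field \eqref{xi} belonging to $U_{\lambda,v}$. Evaluation at $(t_0,x_0)$ is a bounded linear map on $\EE(a)$. Therefore
\[
F(\lambda,v):=\big(\lambda t_0,\ x_0+\xi_{\lambda,v}(t_0,x_0)-t_0v\big),\qquad(\lambda,v)\in\R\times\Pi_0,
\]
is real analytic near $(1,0)$. It takes its values in $\mathcal S$ if $x_0\in E(t_0)$, and in $\mathcal M$ otherwise. Near $(t_0,x_0)$ the manifold in question is a smooth graph over $\R\times\Pi_0$. By \eqref{perp}, the projection of $F$ onto $\R\times\Pi_0$ is an invertible affine map of $(\lambda,v)$. Thus the function describing this graph is real analytic, and the proof is complete. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{An90} S.~Angenent, Nonlinear analytic semiflows. {\em Proc. Roy. Soc. Edinburgh Sect. A} {\bf 115} (1990), 91--107.

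\bibitem{BGS85} W.~Ballmann, M.~Gromov, V.~Schroeder, {\em Manifolds of Nonpositive Curvature}. Birkh\"auser, Boston, 1985.

\bibitem{BR93} L.~Bronsard, F.~Reitich, On three-phase boundary motion and the singular limit of a vector-valued Ginzburg-Landau equation. {\em Arch. Ration. Mech. Anal.} {\bf 124} (1993), 355--379.

\bibitem{CDS24} O.~Chodosh, J.~M.~Daniels-Holgate, F.~Schulze, Mean curvature flow from conical singularities. {\em Invent. Math.} {\bf 238} (2024).

\bibitem{DGK14} D.~Depner, H.~Garcke, Y.~Kohsaka, Mean curvature flow with triple junctions in higher space dimensions. {\em Arch. Ration. Mech. Anal.} {\bf 211} (2014), 301--334.

\bibitem{Fr10} A.~Freire, Mean curvature motion of triple junctions of graphs in two dimensions. {\em Comm. Partial Differential Equations} {\bf 35} (2010), 302--327.

\bibitem{HL23} S.~Hensel, T.~Laux, Weak-strong uniqueness for the mean curvature flow of double bubbles. {\em Interfaces Free Bound.} {\bf 25} (2023); arXiv:2108.01733.

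\bibitem{INS19} T.~Ilmanen, A.~Neves, F.~Schulze, On short time existence for the planar network flow. {\em J. Differential Geom.} {\bf 111} (2019), 39--89.

\bibitem{KT17} L.~Kim, Y.~Tonegawa, On the mean curvature flow of grain boundaries. {\em Ann. Inst. Fourier} {\bf 67} (2017), 43--142.

\bibitem{KNS78} D.~Kinderlehrer, L.~Nirenberg, J.~Spruck, Regularity in elliptic free boundary problems I. {\em J. Analyse Math.} {\bf 34} (1978), 86--119.

\bibitem{Kr16} B.~Krummel, Regularity of minimal submanifolds and mean curvature flows meeting along a common free boundary. Preprint, 2016.

\bibitem{Li25} W.-H.~Liao, Self-expanding solutions to the mean curvature flow for multiphase surfaces with regular junctions. arXiv:2512.02578.

\bibitem{LMPS23} J.~Lira, R.~Mazzeo, A.~Pluda, M.~S\'aez, Short-time existence for the network flow. {\em Comm. Pure Appl. Math.} {\bf 76} (2023).

\bibitem{MNPS} C.~Mantegazza, M.~Novaga, A.~Pluda, F.~Schulze, Evolution of networks with multiple junctions. arXiv:1611.08254.

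\bibitem{Ma80} K.~Masuda, On the regularity of solutions of the nonstationary Navier-Stokes equations. In: {\em Approximation Methods for Navier-Stokes Problems}, Lecture Notes in Math. {\bf 771}, Springer, 1980, 360--370.

\bibitem{MS11} R.~Mazzeo, M.~S\'aez, Self-similar expanding solutions for the planar network flow. {\em S\'emin. Congr.} {\bf 22}, Soc. Math. France, 2011, 159--173.

\bibitem{PS10} J.~Pr\"uss, G.~Simonett, On the two-phase Navier-Stokes equations with surface tension. {\em Interfaces Free Bound.} {\bf 12} (2010), 311--345.

\bibitem{SS07} O.~Schn\"urer, F.~Schulze, Self-similarly expanding networks to curve shortening flow. {\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) {\bf 6} (2007), 511--528.

\bibitem{SW20} F.~Schulze, B.~White, A local regularity theorem for mean curvature flow with triple edges. {\em J. Reine Angew. Math.} {\bf 758} (2020), 281--305.

\bibitem{Si97} L.~Simon, Schauder estimates by scaling. {\em Calc. Var. Partial Differential Equations} {\bf 5} (1997), 391--407.

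\bibitem{So65} V.~A.~Solonnikov, On boundary value problems for linear parabolic systems of differential equations of general form. {\em Proc. Steklov Inst. Math.} {\bf 83} (1965).

\end{thebibliography}

\end{document}
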